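\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{condition}{Condition}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{B.\arabic{lemma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\lv}{\underline v}
\newcommand{\uv}{\overline v}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}
\newcommand{\rem}[1]{\medskip\noindent{\bf Remark #1:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{\sc Efficient Adaptive Quasi-Likelihood\\ for Fixed Designs of Proportional Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
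\maketitle

\begin{abstract}
We determine the minimax risk in a linear model whose design is deterministic and whose dimension is proportional to the sample size. The Cram\'er--Rao bound is shown to be the first term of an increasing sequence of lower bounds, and the risk of least squares the first term of a decreasing sequence of upper bounds. The two sequences meet for all log-concave and all self-decomposable errors with finite variance and Fisher information. The minimax risk then has the form of a weighted least-squares risk, with weights determined by the design and by the Fisher information of the smoothed error density. A tuning-free iteration of weighted least-squares fits attains this risk without knowledge of the error distribution. The design needs leverages bounded away from zero and one, and weighted hat matrices whose off-diagonal entries are small in a fourth-moment sense, at no particular rate. For balanced designs the latter condition is also necessary.
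\end{abstract}

\section{Introduction}\label{sec1}

Regression models built from high-throughput data often retain a number of predictors comparable to the sample size, and their errors are seldom normal. In this paper we find how accurately such a model can be estimated, and we construct an estimator that reaches this accuracy when the error distribution is unknown.

The model is
\begin{equation}\label{model}
Y=S\beta+\eps ,
\end{equation}
where $S$ is a deterministic $n\times s$ matrix of rank $s$ with rows $S_i^T$, and $\eps_1,\dots,\eps_n$ are i.i.d.\ with density $f$, mean zero, variance $\sigma^2$ and Fisher information $\cI$. In a variable selection problem, $S$ consists of the relevant predictors and (\ref{model}) is the model seen by the oracle. We write $H=S(S^TS)^{-1}S^T$.

Bradic, Fan and Wang (2011) asked for a loss function that adapts to $f$ in high dimension. They combined several losses with estimated weights, aiming at the covariance $\cI^{-1}(S^TS)^{-1}$ of the classical theory of adaptive estimation (Stein, 1956; Bickel, 1982). Their normal limits are stated for $s=O(n^{\alpha})$ with $\alpha<2/3$, and for $s=o(n^{1/3})$ when negative weights are allowed. If $s$ is proportional to $n$, a regime singled out by Huber (1973), the target itself has to change: for Gaussian designs, maximum likelihood no longer reaches it (El Karoui et al., 2013; Donoho and Montanari, 2016). What replaces the Fisher information for a given design, and can it be attained when $f$ is unknown?

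The answer has two ingredients. Let $J(\tau)$ be the Fisher information of $f*N(0,\tau)$. For $\tau>0$ and $v\in(0,\infty)^n$, put
\begin{equation}\label{nutau}
\nu(\tau)=\frac1{J(\tau)}-\tau,\qquad
\tau_i(v)=S_i^T\Big(\sum_{j\ne i}S_jS_j^T/v_j\Big)^{-1}S_i .
\end{equation}
Thus $\tau_i(v)$ would be the variance of the $i$-th leave-one-out prediction if the errors had variances $v_j$. We show that the efficient covariance is
\begin{equation}\label{fixed}
\Big(\sum_{i=1}^nS_iS_i^T/v_i^*\Big)^{-1},\qquad\mbox{where}\quad v_i^*=\nu\{\tau_i(v^*)\},\quad i=1,\dots,n .
\end{equation}
More precisely, (\ref{fixed}) gives the asymptotic minimax risk over all estimators that know $f$, and a single estimator that does not know $f$ attains it. No symmetry of $f$ is assumed, and heavy-tailed laws such as Student's are included. For a balanced design, in which all leverages tend to $\kappa\in(0,1)$, the equation becomes $\tau J(\tau)=\kappa$. The only further requirement on the design is then
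\begin{equation}\label{four}
\sum_{i\neq j}H_{ij}^4=o(n),
\end{equation}
and we prove that (\ref{four}) is necessary.

Earlier optimality results in this regime rely on a random design. The equation $\tau J(\tau)=\kappa$ is due to Bean et al.\ (2013), who derived it for the best $M$-estimator under a Gaussian design and a known log-concave $f$; see also Advani and Ganguli (2016). Bayes risks have been computed for designs with independent entries by Barbier et al.\ (2019), and for rotationally invariant designs, under a high-temperature condition, by Li et al.\ (2024). For structured designs the available results describe particular procedures. Lei, Bickel and El Karoui (2018) prove coordinatewise normality of $M$-estimators. Dudeja, Sen and Lu (2022) prove universality of convex penalized least squares with normal errors, for randomly signed designs with coherence $n^{-1/2+o(1)}$. Gorini et al.\ (2026) analyze first-order algorithms on deterministic matrices. We know of no earlier exact lower bound over all estimators for general deterministic designs and non-normal errors in this regime. Moving beyond Gaussian designs is among the open directions listed by Maleki et al.\ (2026). As for adaptation, Feng et al.\ (2026) learn the best convex loss in fixed dimension, and Compton and Schramm (2026) obtain adaptive rates up to logarithmic factors for random designs.

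Section \ref{sec2} describes the estimator. Section \ref{sec3} states the efficiency bound, its attainment and the necessity of (\ref{four}). Section \ref{sec4} verifies the conditions in examples, and Section \ref{sec5} discusses what remains open. Conditions, lemmas and proofs are collected in Appendices A, B and C.

\section{Adaptive leave-one-out quasi-likelihood}\label{sec2}

For $v\in(0,\infty)^n$ let
$$
W(v)=\diag(1/v_i),\qquad V(v)=\{S^TW(v)S\}^{-1},\qquad G(v)=SV(v)S^T .
$$
Let $M(v)$ be the matrix for which $\{M(v)y\}_i$ is the weighted least-squares prediction of $y_i$ from the other $n-1$ observations. The procedure has three steps.

The first step estimates the error distribution. Put $\hat\sigma^2=\|Y-HY\|^2/(n-s)$, let $\hat v^0$ have all entries equal to $\hat\sigma^2$, and compute the leave-one-out residuals $r=Y-M(\hat v^0)Y$. With $x_k=k/\sqrt n$ for integers $|k|\le n$, solve the convex quadratic program
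\begin{equation}\label{qp}
\min_w\int\Big|\frac1n\sum_{j=1}^n\Big\{e^{{\rm i}ur_j}-e^{-\tau_j(\hat v^0)u^2/2}\sum_kw_ke^{{\rm i}ux_k}\Big\}\Big|^2e^{-u^2}du
\end{equation}
subject to $w_k\ge0$, $\sum w_k=1$ and $\sum w_kx_k^2\le\hat\sigma^2$. Let $\hat F$ put mass $w_k$ at $x_k$. If $\hat F$ is a point mass, return the least-squares estimator. Otherwise let $\hat\psi_\tau$ be minus the logarithmic derivative of the density of $\hat F*N(0,\tau)$, let $\hat J(\tau)$ be its Fisher information, and put $\hat\nu(\tau)=1/\hat J(\tau)-\tau$.

The second step forms pseudo-responses. Starting from $Y^0=Y$, compute for $t=0,\dots,n-1$
\begin{equation}\label{iter}
\begin{gathered}
m^t=M(\hat v^t)Y^t,\qquad \hat\tau^t=\tau(\hat v^t),\\
Y_i^{t+1}=m_i^t+\hat\psi_{\hat\tau_i^t}(Y_i-m_i^t)/\hat J(\hat\tau_i^t),\qquad \hat v_i^{t+1}=\hat\nu(\hat\tau_i^t),
\end{gathered}
\end{equation}
and let $\hat\beta^t=V(\hat v^t)S^TW(\hat v^t)Y^t$ for $t\le n$.

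The third step chooses $t$ by a rule in the manner of Lepskii (1991). With $\ell(v)=n^{-1}\tr G(v)$, let $\hat t$ be the largest integer in $\{0,\dots,n\}$ such that
\begin{equation}\label{stop}
\frac1n\|S(\hat\beta^{t'}-\hat\beta^{t})\|^2\le4\{\ell(\hat v^t)-\ell(\hat v^n)\}+\frac{\hat\sigma^2}{t+1}
\quad\mbox{for all }0\le t<t'\le\hat t .
\end{equation}
The estimator is $\hat\beta=\hat\beta^{\hat t}$.

\rem{1} The computation consists of one quadratic program, $n+1$ weighted least-squares fits and one-dimensional integrals. No nonconvex problem is solved, whatever the shape of $f$. The estimator is regression equivariant, so the law of $\hat\beta-\beta$ does not depend on $\beta$.

\rem{2} As in Bradic, Fan and Wang (2011), a quasi-likelihood is learned by quadratic programming and then used in scoring steps. Here each observation has its own quasi-likelihood and its own weight, although the errors are identically distributed. For known $f$, (\ref{iter}) is a form of expectation propagation (Minka, 2001; Opper and Winther, 2005), or of vector approximate message passing (Ma and Ping, 2017; Rangan, Schniter and Fletcher, 2019). We claim no novelty for the form of this iteration.

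\section{Sampling properties and their applications}\label{sec3}

Consider a sequence of designs with $n\to\infty$. A sequence of matrices $B$ is called \emph{diffuse} if its operator norm is bounded and $\sum_{i,j}B_{ij}^4=o(n)$. We write $B^\circ$ for $B$ with its diagonal set to zero. The regularity conditions are in Appendix A. Condition \ref{c1} asks for finite variance and Fisher information and an interval as support. Condition \ref{c2} bounds the leverages and asks that certain matrices $G(v)^\circ$ be diffuse. Condition \ref{c3} asks that $\tau J(\tau)$ be strictly increasing.

\subsection{The efficiency bound}

Let $A=A_n$ be any deterministic nonnegative definite $n\times n$ matrices with bounded operator norm. Define
$$
L_n(b)=\frac1n(b-\beta)^TS^TAS(b-\beta),\qquad
\cR_n=\inf_{\tilde\beta}\sup_{\beta\in\R^s}E_\beta L_n(\tilde\beta),\qquad
\rho_n(v)=\frac1n\tr\{AG(v)\},
$$
where the infimum is over all estimators, which may depend on $f$. The choice $A=I$ gives the prediction error. The loss $\|b-\beta\|^2$ is included if the eigenvalues of $S^TS/n$ are bounded below.

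Let $\lv^t$ and $\uv^t$ be the two solutions of
\begin{equation}\label{rec}
v_i^{t+1}=\nu\{\tau_i(v^t)\}\qquad\mbox{with}\qquad\lv_i^0=1/\cI,\qquad\uv_i^0=\sigma^2 .
\end{equation}
The first increases with $t$ and the second decreases. Note that $\rho_n(\lv^0)$ is the Cram\'er--Rao bound and $\rho_n(\uv^0)$ is the risk of least squares.

\begin{theorem}\label{t1}
Under Conditions \ref{c1} and \ref{c2}, for every fixed $t$,
\begin{equation}\label{sandwich}
\rho_n(\lv^t)-o(1)\le\cR_n\le\rho_n(\uv^t)+o(1).
\end{equation}
If Condition \ref{c3} also holds, then (\ref{fixed}) has a unique solution $v^*$, and
$$
\cR_n=\rho_n(v^*)+o(1).
$$
\end{theorem}

The minimax estimator is the Pitman estimator $\hat\beta^{P}$, the posterior mean under a flat prior. Since $A$ is arbitrary, the last assertion says that $\Cov(S\hat\beta^P)-G(v^*)$ has trace norm $o(n)$.

\rem{3} The main work is the lower bound. The Cram\'er--Rao argument differentiates the likelihood along constant directions in the column space of $S$. We differentiate along directions that depend on the errors. They are built recursively so that the resulting scores reproduce the iteration (\ref{iter}) started from the infeasible pseudo-responses $S_i^T\beta-\cI^{-1}(f'/f)(\eps_i)$. Bracketing a risk by an uninformed and an informed iteration is familiar on sparse graphs, where a neighborhood can be cut out of the graph (Montanari and Tse, 2006). A dense design has no such neighborhoods, and the random directions take their place.

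\subsection{Adaptivity and covariance estimation}

\begin{theorem}\label{t2}
Under Conditions \ref{c1} and \ref{c2}, $L_n(\hat\beta^t)=\rho_n(\uv^t)+o_P(1)$ for every fixed $t$. If Condition \ref{c3} also holds, then
$$
\sup_\beta E_\beta|L_n(\hat\beta)-\cR_n|\to0,\qquad
\frac1nE\|S(\hat\beta-\hat\beta^P)\|^2\to0,\qquad
\max_i\Big|\frac{\hat v_i^n}{v_i^*}-1\Big|=o_P(1).
$$
\end{theorem}

So ignorance of $f$ costs nothing to first order. The last assertion shows that $V(\hat v^n)$ estimates the efficient variance of all contrasts with uniformly vanishing relative error. The next result justifies the corresponding confidence intervals for all but a vanishing fraction of a family of contrasts.

\begin{theorem}\label{t3}
Assume Conditions \ref{c1}--\ref{c3}. Let $b_1,\dots,b_m\in\R^s$ be deterministic with $b_k^TV(v^*)b_k=1$, where $m\le n$ and $\liminf m/n>0$. If the matrix $\Theta$ with rows $b_k^TV(v^*)S^TW(v^*)$ is diffuse, then, with $\Phi$ the standard normal distribution function,
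$$
\frac1m\sum_{k=1}^m\sup_x\big|P\{b_k^T(\hat\beta-\beta)\le x\}-\Phi(x)\big|\to0 .
$$
\end{theorem}

For example, $\Theta$ is diffuse for the standardized coordinates of $\beta$ when $S$ has bounded entries and $S^TS=nI$.

\subsection{Necessity of the design condition}

Call the designs \emph{balanced} if $\max_i|H_{ii}-\kappa|\to0$ for some $\kappa\in(0,1)$. Under Conditions \ref{c1} and \ref{c3}, let $\tau_\kappa$ be the unique root of $\tau J(\tau)=\kappa$.

\begin{theorem}\label{t4}
Let the designs be balanced and let $A=I$. If (\ref{four}) holds, then Condition \ref{c2} holds for every $f$ satisfying Condition \ref{c1}, and under Conditions \ref{c1} and \ref{c3},
$$
\cR_n\to\kappa\nu(\tau_\kappa)=(1-\kappa)\tau_\kappa .
$$
If (\ref{four}) fails, there is a smooth symmetric log-concave $f$, satisfying Conditions \ref{c1} and \ref{c3}, for which $\limsup\cR_n>(1-\kappa)\tau_\kappa$.
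\end{theorem}

\subsection{Estimation after variable selection}

Suppose that $S$ consists of the active columns of an $n\times p$ matrix, with $p$ arbitrary, and that some procedure selects exactly these columns with probability tending to one. Refit the selected model as in Section \ref{sec2}. With probability tending to one the result equals $\hat\beta$, so under Conditions \ref{c1}--\ref{c3} its loss is $\cR_n+o_P(1)$. It therefore matches the best oracle that knows both the active set and the error density, with $s$ of order $n$. Consistency of the selection is a hypothesis here.

\section{Examples}\label{sec4}

\subsection{Error distributions}

A variable $\eps_0$ is self-decomposable if, for every $a\in(0,1)$, it has the law of $a\eps_0$ plus an independent variable.

\begin{proposition}\label{p1}
If $f$ satisfies Condition \ref{c1} and is log-concave or self-decomposable, then Condition \ref{c3} holds.
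\end{proposition}

After centering, the first class contains the normal, double exponential and logistic laws, and the gamma and beta laws with shape parameters above two. The second contains the lognormal laws and Student's laws with more than two degrees of freedom (Steutel and van Harn, 2004). Finite normal mixtures satisfy Condition \ref{c1} but may violate Condition \ref{c3}. For them (\ref{sandwich}) still applies, and it is sharp whenever the two recursions meet uniformly in $n$.

\subsection{Designs}

Since $\sum_{i,j}H_{ij}^2=s$, condition (\ref{four}) holds as soon as $\max_{i\ne j}|H_{ij}|\to0$, however slowly. For an explicit example, let $n\equiv1\pmod 4$ be prime, and take the regressors $\cos(2\pi ki/n)$ and $\sin(2\pi ki/n)$ for the quadratic residues $0<k<n/2$. By Gauss's formula, $H_{ii}=(n-1)/(2n)$ and $H_{ij}=(\pm\sqrt n-1)/(2n)$ for $i\ne j$. In contrast, a one-way layout with a fixed number $k\ge2$ of observations per cell is balanced but violates (\ref{four}). Unequal leverages arise in the following family.

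\begin{proposition}\label{p2}
Let $S_i=\lambda_i\Sigma^{1/2}\xi_i$, where the $\xi_i$ are independent $N(0,I_s)$, $\Sigma$ is any positive definite matrix, and the $\lambda_i$ lie in a fixed compact subset of $(0,\infty)$. If $s/n\to\kappa\in(0,1)$, then almost every realization satisfies Condition \ref{c2} for all $f$ satisfying Condition \ref{c1}. If all $\lambda_i=1$, it is also balanced and satisfies (\ref{four}).
\end{proposition}

\subsection{Asymptotic efficiency comparison}

If $f$ is not normal, the equality cases of the Stam and Cram\'er--Rao inequalities give $1/\cI<\nu(\tau)<\sigma^2$ for every $\tau>0$ (Stam, 1959; Blachman, 1965). Take $A=I$ and $t=1$ in (\ref{sandwich}). It follows, without Condition \ref{c3}, that the maximum risk of every estimator exceeds the Cram\'er--Rao bound by a factor bounded away from one, and that least squares is also inefficient by such a factor. In the setting of Theorem \ref{t4}, the efficient covariance is $\nu(\tau_\kappa)(S^TS)^{-1}$, and the efficiency $\nu(\tau_\kappa)/\sigma^2$ of least squares is nondecreasing in $\kappa$.

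\section{Discussion}\label{sec5}

We have identified the efficiency bound of the linear model for deterministic designs of proportional dimension, and shown that it can be attained adaptively. Three questions remain open. First, when (\ref{fixed}) has several solutions we obtain only the bracket (\ref{sandwich}). For designs with independent entries, Barbier et al.\ (2019) show which fixed point governs the Bayes risk, and we do not know whether their rule extends to all diffuse designs. Second, our results are averages over directions, so they leave $o(n)$ contrasts unaccounted for. Third, the error density is fixed, and no rate of convergence is claimed.

\section*{Appendix A: Regularity Conditions}

\begin{condition}\label{c1}
The density $f$ does not depend on $n$, is absolutely continuous on $\R$, and $\{f>0\}$ is an interval. It has mean zero and finite variance, and $\cI=E\psi(\eps_1)^2<\infty$, where $\psi=-f'/f$.
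\end{condition}

\begin{condition}\label{c2}
(a) For some $c_0>0$ and all large $n$, $c_0\le H_{ii}\le1-c_0$ for all $i$. (b) For every fixed $t$, the matrices $G(\lv^t)^\circ$ and $G(\uv^t)^\circ$ are diffuse.
\end{condition}

For $t=0$, part (b) is (\ref{four}). For unbalanced designs it asks the same of the reweighted hat matrices, whose weights depend on $f$.

\begin{condition}\label{c3}
The function $\tau J(\tau)$ is strictly increasing on $(0,\infty)$. Equivalently, $\nu(\tau)/\tau$ is strictly decreasing.
\end{condition}

Throughout the proofs, $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_F$ is the Frobenius norm, $\|B\|_4^4=\sum_{i,j}B_{ij}^4$, and $B_i$ is the $i$-th row of $B$. We write $\cS$ for the column space of $S$ and $Q=I-H$. Scalar functions and ratios act on vectors coordinatewise. For a sequence of random vectors $\xi\in\R^n$ we use the seminorm
$$
\sn{\xi}=\limsup_n\,(n^{-1}E\|\xi\|^2)^{1/2}.
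$$
Constants $C$ never depend on $n$. Constants implied by $O(\delta)$ or $O(\delta')$ depend only on $f$, $c_0$ and $\sup_n\|A\|$. A matrix with bounded norm and $\|B\|_F^2=o(n)$ is diffuse, and a diffuse matrix has $\sum_iB_{ii}^2=o(n)$.

\setcounter{equation}{0}
\renewcommand{\theequation}{B.\arabic{equation}}
\section*{Appendix B: Lemmas}

Let $E_\tau$ denote expectation for an independent pair $(\eps_0,Z_0)$, where $\eps_0$ has the error law $F$ and $Z_0\sim N(0,\tau)$. Let $R=\eps_0-Z_0$ have density $f_\tau$, and put $\psi_\tau=-f_\tau'/f_\tau$ and
\begin{equation}\label{etae}
\eta_\tau(x,z)=z+\frac{\psi_\tau(x-z)}{J(\tau)},\qquad
e_\tau(x,z)=\frac{\eta_\tau(x,z)}{\nu(\tau)}+\frac z\tau=\frac{z+\tau\psi_\tau(x-z)}{\tau\{1-\tau J(\tau)\}} .
\end{equation}

\begin{lemma}\label{l1}
Let $F$ be any nondegenerate law with finite second moment.

(a) $\tau^2\psi_\tau(r)^2\le E(r-\eps_0)^2$ for all $r$.

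(b) $\nu$ is positive, continuous, nondecreasing and at most $\Var(\eps_0)$. Under Condition \ref{c1}, $\nu\ge1/\cI$.

(c) $E_\tau\eta_\tau=E_\tau Z_0\eta_\tau=0$, $E_\tau\eta_\tau^2=\nu(\tau)$, $E_\tau(e_\tau\mid R)=0$ and $E_\tau Z_0e_\tau=1$.

(d) If $F_k\to F$ weakly with bounded second moments, the corresponding functions $\psi_\tau(r)$ and $J(\tau)$ converge locally uniformly in $r\in\R$ and $\tau>0$.
\end{lemma}

\pf{Lemma \ref{l1}} Differentiating $f_\tau$ gives $\tau\psi_\tau(R)=-E(Z_0\mid R)$. Conditioning on $R=r$ reweights $F$ by a decreasing function of $(r-\eps_0)^2$, which cannot increase the mean of $(r-\eps_0)^2$. This gives (a). Part (c) follows from the same identity, which yields $E_\tau Z_0\psi_\tau(R)=-\tau J(\tau)$. In (d), $f_\tau$ and $f_\tau'$ converge locally uniformly, and the tails of the integral $J(\tau)$ are controlled by tightness and $E_\tau\psi_\tau(R)^4\le3/\tau^2$. The same argument shows that $J$ is continuous. Since $Z_0$ is not a function of $R$, we have $\tau J(\tau)<1$. The rest of (b) follows from the Cram\'er--Rao inequality $1/J(\tau)\le\Var(\eps_0)+\tau$ and Stam's (1959) inequality $1/J(\tau+a)\ge1/J(\tau)+a$, where $J(0)=\cI$.

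\begin{lemma}\label{l2}
Assume Condition \ref{c2}(a), and let the entries of $v,v'$ lie in a fixed compact subset of $(0,\infty)$.

(a) The map $\tau(\cdot)$ is coordinatewise nondecreasing and homogeneous of degree one. The numbers $\tau_i(v)$ and $G(v)_{ii}$ are bounded away from $0$ and $\infty$. The matrices $G(v)$ and $M(v)$ have bounded norm, and change in norm by at most $C\max_i|v_i-v_i'|$ when $v$ is replaced by $v'$.

(b) Let $\Gamma=\diag(G_{ii})$ and $N=\Gamma^{-1}G^\circ$. Then $M=\diag(\tau)NW$ and $MS=S$. The matrix $\Omega=M\diag(v)M^T$ has $\Omega_{ii}=\tau_i$ and $|\Omega_{ij}|\le C|G_{ij}|$ for $i\ne j$.

(c) Under Condition \ref{c1}, $1/\cI\le\lv^t\le\lv^{t+1}\le\uv^{t+1}\le\uv^t\le\sigma^2$. If Condition \ref{c3} also holds, both sequences converge to the unique solution $v^*$ of (\ref{fixed}), uniformly in $i$ and $n$.
\end{lemma}

\pf{Lemma \ref{l2}} Monotonicity and homogeneity are clear from (\ref{nutau}). The Sherman--Morrison formula gives $1/G_{ii}=1/\tau_i+1/v_i$ and the stated form of $M$. In particular $\tau_i(1,\dots,1)=H_{ii}/(1-H_{ii})$. The remaining parts of (a) and (b) follow from $\|G(v)\|\le\max_iv_i$, $GWS=S$ and
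\begin{gather*}
G(v)-G(v')=G(v)\{W(v')-W(v)\}G(v'),\\
NWN^T=\Gamma^{-1}G\Gamma^{-1}-WG\Gamma^{-1}-\Gamma^{-1}GW+W .
\end{gather*}

The map in (\ref{rec}) is continuous and monotone, with values in $[1/\cI,\sigma^2]^n$. Hence the two sequences are monotone, their limits are fixed points, and every fixed point lies between them. Let $\lambda_t=\max_i\uv_i^t/\lv_i^t$. By (a), $\lambda_{t+1}\le\omega(\lambda_t)$, where $\omega(\lambda)$ is the maximum of $\nu(\lambda\tau)/\nu(\tau)$ over a fixed compact interval containing all $\tau_i(\lv^t)$. The function $\omega$ is continuous and nondecreasing, and $\omega(\lambda)<\lambda$ for $\lambda>1$ by Condition \ref{c3}. So $\lambda_t\to1$ uniformly in $n$.

\bigskip

From now on Conditions \ref{c1} and \ref{c2} are in force. Write $\eps_i=T(g_i)$, where $g\sim N(0,I_n)$ and $T=F^{-1}\circ\Phi$ is a $C^1$ diffeomorphism of $\R$ onto $\{f>0\}$. The symbols $\nabla$ and $\partial_j$ refer to $g$, so that $\partial/\partial\eps_j=\gamma(g_j)\partial_j$ with $\gamma=1/T'$ continuous. We use the Gaussian Poincar\'e inequalities $E|h-Eh|^q\le CE\|\nabla h\|^q$ for $q=2,4$.

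The following definitions concern sequences indexed by $n$.
\begin{itemize}
\item A smooth map $d:\R^n\to\R^n$ is \emph{regular} if $\|\nabla d\|\le C$, and $\partial_jd=0$ whenever $|g_j|\ge C$. A \emph{multiplier} is a matrix $\diag\{d(g)\}$ with $d$ regular and $\max_i|d_i|\le C$.
\item A \emph{chain} is a product $M_1D_1\cdots M_rD_r$ of fixed length $r\ge1$, where the $M_a$ are deterministic and diffuse, the $D_a$ are multipliers, and $ED_a=0$ for $a<r$. Sums of chains have a fixed number of terms.
\item A \emph{field} is a regular map $Z$ with $EZ=0$ whose Jacobian is a sum of chains.
\end{itemize}

\begin{lemma}\label{l3}
Let $P$ be a sum of chains and $D$ a multiplier with $ED=0$. Then
$$
{\rm (i)}\ E\|P\|_4^4=o(n),\qquad{\rm (ii)}\ \sum_iE\|\nabla P_i\|^2=o(n),\qquad{\rm (iii)}\ \|E(DP)\|_F^2=o(n).
$$
\end{lemma}

\pf{Lemma \ref{l3}} It suffices to treat one chain. Write $P=P^{(a)}D_aK^{(a)}$, where $P^{(a)}=M_1D_1\cdots M_a$. All these factors have bounded norm, so the product rule gives
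\begin{equation}\label{grad}
\|\nabla P_i\|\le C\sum_{a\le r}\max_k|P^{(a)}_{ik}|,\qquad
\|\nabla P_{ij}\|^2\le C\sum_{a\le r}\sum_k(P^{(a)}_{ik})^2(K^{(a)}_{kj})^2 .
\end{equation}
The term $a=r$ is absent if $D_r=I$. By the first bound and the Cauchy--Schwarz inequality, (i) for all lengths up to $r$ implies (ii) for length $r$. Next, for a unit vector $u$, the Poincar\'e inequality gives $|E(D_{ii}P_iu)|^2\le CE\|\nabla P_i\|^2$. So (ii) implies (iii).

We prove (i) by induction on $r$. We may take $D_r=I$, and then $r=1$ is trivial. For $r>1$ write $P=M_1D_1P'$. By (iii) for $P'$, $\|EP\|_F^2=o(n)$, so $EP$ is diffuse. The matrix with entries $(K^{(a)}_{kj})^2$ has bounded row and column sums, and hence bounded norm. By (\ref{grad}) and the Poincar\'e inequality with $q=4$,
$$
E\|P-EP\|_4^4\le C\sum_{a<r}\sum_iE\sum_j\Big\{\sum_k(P^{(a)}_{ik})^2(K^{(a)}_{kj})^2\Big\}^2\le C\sum_{a<r}E\|P^{(a)}\|_4^4=o(n).
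$$

\bigskip

The next lemma is the second-order Poincar\'e inequality of Chatterjee (2009) and Nourdin, Peccati and Reinert (2009). Lei, Bickel and El Karoui (2018) used it for fixed-design regression. Put $\alpha(h)=(E\|\nabla^2h\|^2)^{1/2}$.

\begin{lemma}\label{l4}
Let $\xi=(\xi_1,\dots,\xi_q)$, with $q$ fixed, be smooth centered functions of $g$ with $\|\nabla\xi_a\|\le C$. Let $\xi'\sim N(0,\Sigma)$ with $\|\Sigma\|\le C$, and let $h\in C^2(\R^q)$ satisfy $\|\nabla^2h(x)\|\le C(1+\|x\|)$. Then
$$
|Eh(\xi)-Eh(\xi')|\le C'\Big\{\sum_a\alpha(\xi_a)+\|\Cov(\xi)-\Sigma\|\Big\}.
$$
\end{lemma}

\pf{Lemma \ref{l4}} Take $g$, a copy $g'$ and $\xi'$ independent, and put
$$
\Lambda_{ab}=\int_0^1\nabla\xi_a(ug+\sqrt{1-u^2}\,g')\cdot\nabla\xi_b(g)\,du .
$$
Gaussian integration by parts gives $E\Lambda=\Cov(\xi)$ and
$$
Eh(\xi)-Eh(\xi')=\frac12\int_0^1\sum_{a,b}E\big[(\Lambda_{ab}-\Sigma_{ab})\,\partial_{ab}h(\sqrt u\,\xi+\sqrt{1-u}\,\xi')\big]du .
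$$
By the Poincar\'e inequality, $\Var(\Lambda_{ab})\le C\{\alpha(\xi_a)^2+\alpha(\xi_b)^2\}$. Now apply the Cauchy--Schwarz inequality.

\bigskip

By Lemma \ref{l3}, every field $Z$ satisfies
\begin{equation}\label{fieldfacts}
\sum_i\alpha(Z_i)=o(n),\qquad E(Zg^T)=E\nabla Z\ \mbox{ is diffuse}.
\end{equation}
Let $\tau_1,\dots,\tau_n$ be deterministic and lie in a fixed compact subset of $(0,\infty)$. We say that a random vector $Z$ is \emph{$\tau$-normal} if
\begin{equation}\label{normal}
E\Big|\frac1n\sum_ib_i\{h(\eps_i,Z_i,\tau_i)-E_{\tau_i}h(\eps_0,Z_0,\tau_i)\}\Big|\to0
\end{equation}
for all bounded deterministic $b_i$ and all continuous $h$ with $|h(x,z,\tau)|\le C(1+x^2+z^2)$. The $b_i$ allow $h$ to depend on $i$ through a finite list of functions. They also show that the means $Eh(\eps_i,Z_i,\tau_i)$ are within $o(1)$ of their counterparts under $E_{\tau_i}$, apart from $o(n)$ indices.

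By truncation, it is enough to verify $\sum_i(EZ_i^2-\tau_i)=o(n)$ together with (\ref{normal}) for $h$ smooth and compactly supported in $(T^{-1}x,z,\tau)$. This has two consequences. First, a limit of $\tau$-normal vectors in $\sn{\cdot}$ is $\tau$-normal. Second, a field with $\sum_i|EZ_i^2-\tau_i|=o(n)$ is $\tau$-normal. Indeed, the mean of the average in (\ref{normal}) tends to zero by Lemma \ref{l4} and (\ref{fieldfacts}), and its variance is $O(1/n)$ by the Poincar\'e inequality.

Call a regular centered map $\zeta$ an \emph{input} if $\nabla\zeta=D_0+D_1P$, where $D_0,D_1$ are multipliers, $ED_1=0$ and $P$ is a sum of chains. Then $B\zeta$ is a field for every deterministic diffuse $B$. We say that the input \emph{has variances $v$} if $\|\Cov(\zeta)-\diag(v)\|_F^2=o(n)$.

Let $v^t$ be either solution of (\ref{rec}), and put $\tau^t=\tau(v^t)$. Set $\eta^0=\eps$ for the upper solution and $\eta^0=\psi(\eps)/\cI$ for the lower one, and define
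\begin{equation}\label{ideal}
Z^t=M(v^t)\eta^t,\qquad\eta_i^{t+1}=\eta_{\tau_i^t}(\eps_i,Z_i^t).
\end{equation}

\begin{lemma}\label{l5}
For each fixed $t$ the following hold.

(a) $\eta^t$ is a limit in $\sn{\cdot}$ of inputs with variances $v^t$.

(b) $Z^t$ is a limit in $\sn{\cdot}$ of fields $\tilde Z$ for which $\Cov(\tilde Z)^\circ$ is diffuse and $\sum_i|E\tilde Z_i^2-\tau_i^t|=o(n)$. In particular, $Z^t$ is $\tau^t$-normal.

(c) For deterministic $B,B'$ of bounded norm and fixed $t'$,
$$
E\|B\eta^t\|^2=\tr\{B\diag(v^t)B^T\}+o(n),\qquad\Var\big(\|B\eta^t+B'\eta^{t'}\|\big)=o(n).
$$
\end{lemma}

\pf{Lemma \ref{l5}} By Lemma \ref{l2}(b) and Condition \ref{c2}, $M(v^t)$ and $\Omega^\circ$ are diffuse. So (a) implies (b). Part (c) holds for inputs, by definition and by the Poincar\'e inequality, and it passes to limits. It remains to prove (a). For $t=0$, approximate $\eta_i^0$ in $L^2$ by a function of $g_i$ in $C_c^\infty(\R)$, then center and rescale.

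Assume (a) at step $t$, and let $\delta>0$ be small. By continuity in $\tau$ and compactness, we can choose functions $\phi_i$ from a finite subset of $C_c^\infty(\R^2)$, the same for all $n$, such that
$$
E_{\tau_i^t}\{\phi_i(T^{-1}\eps_0,Z_0)-\eta_{\tau_i^t}(\eps_0,Z_0)\}^2\le\delta^2 .
$$
Since $Z^t$ is $\tau^t$-normal and the $\phi_i$ are Lipschitz, there is a field $\tilde Z$ as in (b) with $\sn{\phi(g,\tilde Z)-\eta^{t+1}}\le2\delta$. Put
$$
\chi_i(y,z)=\phi_i(y,z)-a_i-b_iz,\qquad a_i=E\phi_i(g_i,\tilde Z_i),\qquad b_i=E\partial_z\phi_i(g_i,\tilde Z_i).
$$
Then $\zeta_i=\chi_i(g_i,\tilde Z_i)$ defines an input. The numbers $a_i$, $b_i$ and $E\zeta_i^2$ are bounded. Apart from $o(n)$ indices, they are within $o(1)$ of their counterparts under $E_{\tau_i^t}$. By Lemma \ref{l1}(c) and $\tau E_\tau\partial_z\phi_i=E_\tau Z_0\phi_i$, these counterparts are $O(\delta)$, $O(\delta)$ and some $u_i=v_i^{t+1}+O(\delta)$. Hence the input with coordinates $(v_i^{t+1}/u_i)^{1/2}\zeta_i$ is within $O(\delta)$ of $\eta^{t+1}$. It has variances $v^{t+1}$ provided that $B=\Cov(\zeta)^\circ$ satisfies $\|B\|_F^2=o(n)$.

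We first show that $B$ is diffuse. Its norm is bounded by the Poincar\'e inequality. For $k\ne l$ put $\alpha_k=\alpha(\tilde Z_k)$ and $c_{kl}=|E\tilde Z_k\tilde Z_l|+|E\tilde Z_kg_l|+|E\tilde Z_lg_k|$, so that $\sum_{k\ne l}c_{kl}^4=o(n)$. Use Lemma \ref{l4} to compare $(g_k,\tilde Z_k,g_l,\tilde Z_l)$ with two independent normal pairs having the same within-pair covariances. Under the normal law $\chi_k$ has mean at most $C\alpha_k$ in absolute value, again by Lemma \ref{l4}. Thus $|B_{kl}|\le C(\alpha_k+\alpha_l+c_{kl})$. Since $\sum_l|B_{kl}|^3\le C$ and $\|B\|_4^4\le Cn$, H\"older's inequality gives
$$
\|B\|_4^4\le C\sum_k\alpha_k+C\|B\|_4^3\Big(\sum_{k\ne l}c_{kl}^4\Big)^{1/4}=o(n).
$$

It follows that $X=B\zeta$ is itself a field, and $\|B\|_F^2=\sum_kE\zeta_kX_k$. Apply Lemma \ref{l4} to $(g_k,\tilde Z_k,X_k)$, and integrate by parts under the normal law $E'$ with the same covariance. This gives
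$$
\big|E\zeta_kX_k-E'(\partial_y\chi_k)E(g_kX_k)-E'(\partial_z\chi_k)E(\tilde Z_kX_k)\big|\le C\{\alpha_k+\alpha(X_k)\}.
$$
By the choice of $b_k$ and Lemma \ref{l4}, $|E'\partial_z\chi_k|\le C\alpha_k$. By (\ref{fieldfacts}), $\sum_k|Eg_kX_k|=o(n)$. Summing over $k$ yields $\|B\|_F^2=o(n)$, which completes the induction.

\bigskip

The last two lemmas construct the directions described in Remark 3. Let $\mathcal K$ be the set of functions $k(x,z)=k_0(T^{-1}x,z)$ with $k_0\in C_c^\infty(\R^2)$, and put
$$
\cD_\tau k=\{\psi(x)+z/\tau\}k-\partial_xk-\partial_zk .
$$

\begin{lemma}\label{l6}
For every $\tau>0$, $\inf_{k\in\mathcal K}E_\tau(\cD_\tau k-e_\tau)^2=0$.
\end{lemma}

\pf{Lemma \ref{l6}} Let $\pi$ be the joint density of $(\eps_0,Z_0)$, so that $\pi\cD_\tau k=-(\partial_x+\partial_z)(\pi k)$. Suppose that $q\in L^2(\pi)$ is orthogonal to every $\cD_\tau k$. Take $h_1\in C_c^\infty(\{f>0\})$ and $h_2\in C_c^\infty(\R)$. The function $h_1/f$ has compact support and a square integrable derivative. Mollifying it in the variable $T^{-1}x$ approximates it uniformly, and its derivative in $L^2$. So the orthogonality extends to $k=h_1h_2/\pi$, that is,
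$$
\iint q\,(\partial_x+\partial_z)(h_1h_2)\,dx\,dz=0 .
$$
Hence $(\partial_x+\partial_z)q=0$ as a distribution on the strip $\{f>0\}\times\R$. Each line $x-z=r$ meets the strip in an interval, so $q$ is a function of $x-z$. By Lemma \ref{l1}(c), $q$ is orthogonal to $e_\tau$. Therefore $e_\tau$ lies in the closure of $\cD_\tau\mathcal K$.

\bigskip

For a vector field $u(\eps)$ define
$$
\partial^*u=\sum_j\{\psi(\eps_j)u_j-\partial u_j/\partial\eps_j\},
$$
and let $\partial^*$ act on a matrix row by row. If $u$ is bounded and $u,h$ are $C^1$ and Lipschitz in $\eps$, then Condition \ref{c1} permits integration by parts:
\begin{equation}\label{ibp}
E(h\,\partial^*u)=E(u\cdot\nabla_\eps h).
\end{equation}
For each $n$, the entries of regular maps and of chains are bounded, $C^1$ and Lipschitz in $\eps$, because they do not vary with $g_j$ outside a compact interval.

\begin{lemma}\label{l7}
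Let $\eta^t$ correspond to $v^t=\lv^t$. For every $t$ and $\delta>0$ there is a random matrix $U=D(I+P)$, with $D$ a centered multiplier and $P$ a sum of chains, such that every row of $U$ lies in $\cS$ and
$$
\sn{\psi(\eps)+\partial^*U-W(\lv^t)\eta^t}\le\delta .
$$
\end{lemma}

\pf{Lemma \ref{l7}} For $t=0$ take $U=0$. Assume the result at step $t$, and write $\tau=\tau^t$, $Z=Z^t$, and $G,\Gamma,N$ for the matrices associated with $\lv^t$. Errors in vector identities below are measured in $\sn{\cdot}$.

By Lemma \ref{l6} and compactness, choose $k_i$ from a finite subset of $\mathcal K$ with $E_{\tau_i}(\cD_{\tau_i}k_i-e_{\tau_i})^2\le\delta^2$. Since $Z$ is $\tau$-normal,
\begin{equation}\label{loc}
\sn{\cD_\tau k(\eps,Z)-e_\tau(\eps,Z)}\le\delta .
\end{equation}
To apply (\ref{normal}) here, first approximate $\psi$ in $L^2(F)$ by a bounded continuous function, which is allowed because the $k_i$ are bounded.

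With the $k_i$ fixed, let $\delta'>0$ be small. Take $U$ from step $t$ with accuracy $\delta'$, and a field $\tilde Z$ from Lemma \ref{l5}(b) within $\delta'$ of $Z$. Define
$$
P'=N(I+U),\qquad B=I+P'=\Gamma^{-1}G+NU .
$$
Then $P'$ is a sum of chains, and the rows of $B$ lie in $\cS$. As $NW(\lv^t)\eta^t=Z/\tau$,
\begin{equation}\label{divB}
\partial^*P'=N\{\psi(\eps)+\partial^*U\}=\tilde Z/\tau+O(\delta'),\qquad\partial^*B=\psi(\eps)+\partial^*P' .
\end{equation}

We claim that moving along $B_i$ changes both $\eps_i$ and $\tilde Z_i$ at nearly unit speed:
\begin{equation}\label{speed}
\sn{(B_{ii}-1)_i}=0,\qquad\sn{(B_i\cdot\nabla_\eps\tilde Z_i-1)_i}=O(\delta').
\end{equation}
The first statement follows from Lemma \ref{l3}(i). For the second, note that $\nabla_\eps\tilde Z=\nabla\tilde Z\diag\{\gamma(g_j)\}$ involves $\gamma$ only on a compact interval. Approximating $\gamma$ there by a function in $C_c^\infty(\R)$ shows that $\nabla_\eps\tilde Z$ is a uniform limit, in operator norm, of sums of chains. By Lemma \ref{l3}(i), its diagonal is negligible in $\sn{\cdot}$. By Lemma \ref{l3}(ii) and the Poincar\'e inequality, the bounded variables $c_i=P'_i\cdot\nabla_\eps\tilde Z_i$ satisfy $\sum_i\Var(c_i)=o(n)$. Their means are given by (\ref{ibp}):
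$$
Ec_i=E\tilde Z_i^2/\tau_i+E\{\tilde Z_i(\partial^*P'_i-\tilde Z_i/\tau_i)\}.
$$
Apart from $o(n)$ indices, $E\tilde Z_i^2=\tau_i+o(1)$. So (\ref{divB}) and the Cauchy--Schwarz inequality prove (\ref{speed}).

Evaluate $k_i$ and its derivatives at $(\eps_i,\tilde Z_i)$. The product rule gives
$$
\partial^*(k_iB_i)=k_i\,\partial^*B_i-B_{ii}\,\partial_xk_i-(B_i\cdot\nabla_\eps\tilde Z_i)\,\partial_zk_i .
$$
By (\ref{divB}) and (\ref{speed}), this vector tends to $\cD_\tau k(\eps,Z)$ as $\delta'\to0$. Here we use that the $k_i$ are fixed, that they and their derivatives are bounded and Lipschitz in $z$, and that $\psi\in L^2(F)$ can be truncated. By (\ref{loc}), the vector equals $e_\tau(\eps,Z)+O(\delta)$ once $\delta'$ is small enough.

Let $\bar k_i=Ek_i(\eps_i,\tilde Z_i)$. Apart from $o(n)$ indices, $\bar k_i$ is within $o(1)$ of
$$
E_{\tau_i}k_i=E_{\tau_i}(Z_0\cD_{\tau_i}k_i)=1+O(\delta),
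$$
by Lemma \ref{l1}(c). Since $\bar k_i$ and $E\tilde Z_i^2$ are bounded, (\ref{divB}) shows that the vector with entries $\bar k_i\partial^*B_i$ equals $\psi(\eps)+Z/\tau+O(\delta)$ for small $\delta'$. Finally, $U'=\diag(k_i-\bar k_i)B$ has the required form, its rows lie in $\cS$, and by (\ref{etae}),
$$
\psi(\eps)+\partial^*U'=e_\tau(\eps,Z)-Z/\tau+O(\delta)=W(\lv^{t+1})\eta^{t+1}+O(\delta).
$$
As $\delta$ is arbitrary, this completes the induction.

\setcounter{equation}{0}
\renewcommand{\theequation}{C.\arabic{equation}}
\section*{Appendix C: Proofs of Theorems}

The Pitman estimator has error
$$
e^*=S(\hat\beta^P-\beta)=H\eps-E(H\eps\mid Q\eps)=\eps-E(\eps\mid Q\eps).
$$
In a location family with quadratic loss, a best equivariant estimator with finite risk is minimax (Kiefer, 1957). Hence $\cR_n=n^{-1}E\,e^{*T}Ae^*$. If $e$ is the error in the fitted values of another equivariant estimator, then $e-e^*$ is a function of $Q\eps$, so
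\begin{equation}\label{pyth}
E\|e-e^*\|^2=E\|e\|^2-E\|e^*\|^2 .
\end{equation}

\pf{Theorem \ref{t1}} For the upper bound, run (\ref{iter}) with the true $F$ and $\sigma^2$. Since $MS=S$, the pseudo-responses are $S\beta+\eta^t$, with $\eta^t$ the upper sequence in (\ref{ideal}). The error in the fitted values is
\begin{equation}\label{et}
e^t=G(\uv^t)W(\uv^t)\eta^t .
\end{equation}
By Lemma \ref{l5}(c) and $GWG=G$, the risk is $\rho_n(\uv^t)+o(1)$, whatever the value of $\beta$.

For the lower bound, let $G=G(\lv^t)$, take $U$ from Lemma \ref{l7}, and put
$$
\xi=\partial^*\{G(I+U)\}=G\{\psi(\eps)+\partial^*U\}.
$$
The rows of $G(I+U)$ lie in $\cS$, so they are orthogonal to the gradient of every smooth function of $Q\eps$. By (\ref{ibp}), $E(\xi\mid Q\eps)=0$ and
$$
E(\xi e^{*T})=E(\xi\eps^T)=G(I+EU).
$$
Lemma \ref{l3}(iii) gives $\|EU\|_F^2=o(n)$, so $n^{-1}E\,e^{*T}A\xi=\rho_n(\lv^t)+o(1)$. By Lemmas \ref{l7} and \ref{l5}(c), $n^{-1}E\,\xi^TA\xi=\rho_n(\lv^t)+O(\delta)+o(1)$. Since $A$ is nonnegative definite,
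$$
\cR_n\ge\frac1nE(2e^{*T}A\xi-\xi^TA\xi)=\rho_n(\lv^t)+O(\delta)+o(1).
$$
Letting $\delta\to0$ proves (\ref{sandwich}). The last assertion follows from Lemma \ref{l2}(a) and (c).

\pf{Theorem \ref{t2}} In this proof $\eta^t$, $Z^t$ and $\tau^t$ refer to the upper sequence.

We first show that $\hat F\to F$ weakly in probability. Lemma \ref{l5}(c) gives $\hat\sigma^2\to\sigma^2$ in probability, since $n-s\ge c_0n$. The residuals are $r=\eps-Z^0$. With $\varphi_F$ the characteristic function of $F$, (\ref{normal}) gives, for each $u$,
$$
\frac1n\sum_j\big\{e^{{\rm i}ur_j}-e^{-\tau_j(\hat v^0)u^2/2}\varphi_F(u)\big\}=o_P(1).
$$
Scale $F$ by $\min(1,\hat\sigma/\sigma)$ and round toward zero to the grid. The resulting law is feasible in (\ref{qp}) and tends to $F$, so by bounded convergence the minimum in (\ref{qp}) is $o_P(1)$. With probability tending to one the $\tau_j(\hat v^0)$ are bounded, and hence $\int|\varphi_{\hat F}-\varphi_F|^2e^{-Cu^2}du=o_P(1)$. The moment constraint gives tightness, and the claim follows. Thus Lemma \ref{l1}(d) applies to $\hat F$ in probability.

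Next we show by induction that, for fixed $t$,
\begin{equation}\label{plug}
\max_i|\hat v_i^t-\uv_i^t|=o_P(1),\qquad\|Y^t-S\beta-\eta^t\|^2=o_P(n).
\end{equation}
This holds for $t=0$. If it holds at $t$, Lemma \ref{l2} gives $\max_i|\hat\tau_i^t-\tau_i^t|=o_P(1)$, and $\hat Z=m^t-S\beta$ satisfies $\|\hat Z-Z^t\|^2=o_P(n)$. The first part of (\ref{plug}) at $t+1$ follows from Lemma \ref{l1}(d). For the second part we need
$$
\sum_i\{\hat\psi_{\hat\tau_i^t}(\eps_i-\hat Z_i)-\psi_{\tau_i^t}(\eps_i-Z_i^t)\}^2=o_P(n).
$$
Terms with $\eps_i-Z_i^t$ in a given compact set and $\hat Z_i-Z_i^t$ small are uniformly small, by Lemma \ref{l1}(d). By Lemma \ref{l1}(a), every other term is at most $C\{1+(\eps_i-Z_i^t)^2+(\hat Z_i-Z_i^t)^2\}$. Their contribution is negligible, because (\ref{normal}) makes the $(\eps_i-Z_i^t)^2$ uniformly integrable on average. This proves (\ref{plug}). Consequently
\begin{equation}\label{close}
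\|S(\hat\beta^t-\beta)-e^t\|^2=o_P(n),
\end{equation}
with $e^t$ as in (\ref{et}), and Lemma \ref{l5}(c) gives the first assertion of the theorem.

Now assume Condition \ref{c3}. By Lemma \ref{l1}(b), $\hat\nu$ is nondecreasing and at most $\hat\sigma^2$, so $\hat v^t$ decreases with $t$. Fix $a\in(0,1)$. On compact sets, $\nu(a\tau)-a\nu(\tau)$ is bounded below by a positive constant. So with probability tending to one, $\hat v^0\ge av^*$ and $\hat\nu\{\tau(av^*)\}\ge av^*$. On that event monotonicity gives $av^*\le\hat v^n\le\hat v^t$ for all $t\le n$. By (\ref{plug}) and Lemma \ref{l2}(c), $\max_i|\hat v_i^n/v_i^*-1|=o_P(1)$.

Put $\Delta_t=\ell(\uv^t)-\ell(v^*)$, which decreases to zero uniformly in $n$. The right side of (\ref{stop}) is $4\Delta_t+\sigma^2/(t+1)+o_P(1)$. By (\ref{pyth}) and Theorem \ref{t1} with $A=I$,
\begin{equation}\label{gap}
n^{-1}E\|e^t-e^*\|^2=\Delta_t+o(1).
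\end{equation}
For fixed $t<t'$, the triangle inequality, Lemma \ref{l5}(c) and (\ref{close}) therefore bound the left side of (\ref{stop}) by $4\Delta_t+o_P(1)$. Hence $\hat t\to\infty$ in probability, and for each fixed $t$,
$$
n^{-1}\|S(\hat\beta-\hat\beta^t)\|^2\le4\Delta_t+\sigma^2/(t+1)+o_P(1).
$$
Letting $t\to\infty$ gives $L_n(\hat\beta)=\rho_n(v^*)+o_P(1)=\cR_n+o_P(1)$.

Finally, (\ref{stop}) with $t=0$ gives $\|S\hat\beta-HY\|^2\le5n\hat\sigma^2$. So $L_n(\hat\beta)\le C\|\eps\|^2/n$, which is uniformly integrable, and the convergence holds in mean. It is uniform in $\beta$ by equivariance. Taking $A=I$ and using (\ref{pyth}) gives $E\|S(\hat\beta-\hat\beta^P)\|^2=o(n)$.

\pf{Theorem \ref{t3}} Add zero rows to make $\Theta$ square. The contrasts are the first $m$ coordinates of $\Theta S(\hat\beta-\beta)$, and $\Theta G(v^*)W(v^*)=\Theta$. By Theorem \ref{t2}, (\ref{gap}) and Lemma \ref{l2},
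$$
\sn{\Theta S(\hat\beta-\beta)-\Theta\eta^t}\to0\qquad\mbox{as }t\to\infty .
$$
By Lemma \ref{l5}(a), $\Theta\eta^t$ is a limit of fields whose variances are, on average, within $o(1)$ of the diagonal of $\Theta\diag(\uv^t)\Theta^T$. As $t\to\infty$, the first $m$ entries of this diagonal tend uniformly to $b_k^TV(v^*)b_k=1$. Lemma \ref{l4} and (\ref{fieldfacts}) now give
$$
\frac1m\sum_{k=1}^m\Big|Eh\{b_k^T(\hat\beta-\beta)\}-\int h\,d\Phi\Big|\to0
$$
for every bounded smooth $h$ with two bounded derivatives. Approximating the indicators of finitely many half-lines, and using the continuity of $\Phi$, completes the proof.

\pf{Theorem \ref{t4}} For a balanced design, $\tau_i(1,\dots,1)\to\kappa/(1-\kappa)$ uniformly. By Lemma \ref{l2}(a) and induction, the entries of either sequence $v^t$ converge uniformly to a constant $u_t$, where $u_{t+1}=\nu\{\kappa u_t/(1-\kappa)\}$. So $\|G(v^t)-u_tH\|\to0$, and (\ref{four}) implies Condition \ref{c2}. With $\tau=\kappa u/(1-\kappa)$, the equation $u=\nu(\tau)$ reads $\tau J(\tau)=\kappa$. The limit of $\cR_n$ now follows from (\ref{sandwich}).

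For the converse, let $f(x)\propto\exp(-x^2/2+\theta\cos x)$ with $0<\theta\le1/2$, and let $\sigma_\theta^2$ be its variance. This density is log-concave and $\psi(x)=x+\theta\sin x$. By (\ref{ibp}), $E\{H\psi(\eps)\mid Q\eps\}=0$, so $E(H\eps\mid Q\eps)=-\theta HE(\sin\eps\mid Q\eps)$. Therefore
$$
n\cR_n=s\sigma_\theta^2-\theta^2E\|HE(\sin\eps\mid Q\eps)\|^2 .
$$
Suppose that a law has density $e^h$ with respect to a standard normal law, with $\|\nabla h\|\le a$. Then the two laws are within quadratic Wasserstein distance $a$, by the Gaussian logarithmic Sobolev and transport inequalities (Ledoux, 2001). Apply this with $a=\theta\sqrt n$ to the conditional law of $H\eps$ on $\cS$ given $Q\eps$. It gives
$$
\|E(\sin\eps\mid Q\eps)-\diag(e^{-H_{ii}/2})\sin(Q\eps)\|\le\theta\sqrt n .
$$
Applied to the law of $\eps$, it lets us replace $\sin(Q\eps)$ by $\sin(Qg)$ at the same cost in root mean square. Now
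$$
E\{\sin(Qg)_i\sin(Qg)_j\}=e^{-(Q_{ii}+Q_{jj})/2}\sinh Q_{ij},\qquad\sum_{i,j}H_{ij}Q_{ij}=0 .
$$
With $q(x)=\sinh x-x$, it follows that
\begin{equation}\label{expand}
\cR_n=\kappa\sigma_\theta^2-\frac{\theta^2}{e}\kappa\,q(1-\kappa)+\frac{\theta^2}{en}\sum_{i\ne j}H_{ij}\,q(H_{ij})+O(\theta^3)+o(1),
\end{equation}
with an absolute constant in $O(\theta^3)$. This holds for every balanced sequence. Apply it first to one that satisfies (\ref{four}), which exists by Proposition \ref{p2}. By the first part of the theorem and Proposition \ref{p1}, the first two terms of (\ref{expand}) equal $(1-\kappa)\tau_\kappa+O(\theta^3)$. Since $xq(x)\ge x^4/6$, any balanced sequence has
$$
\limsup_n\cR_n\ge(1-\kappa)\tau_\kappa+\frac{\theta^2}{6e}\limsup_n\frac1n\sum_{i\ne j}H_{ij}^4-C\theta^3 .
$$
If (\ref{four}) fails, a small $\theta$ gives the result.

\pf{Proposition \ref{p1}} If $f$ is log-concave, so is $f_\tau$, and
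$$
0\le\psi_\tau'(R)=1/\tau-\Var(\eps_0\mid R)/\tau^2<1/\tau .
$$
We have $J(\tau)=E_\tau\psi_\tau'(R)>0$ and $J'(\tau)=-E_\tau\psi_\tau'(R)^2$ (McKean, 1966). Hence $\{\tau J(\tau)\}'=E_\tau[\psi_\tau'(R)\{1-\tau\psi_\tau'(R)\}]>0$.

Now let $f$ be self-decomposable. The number $\tau J(\tau)$ is the Fisher information of $X_\tau=\eps_0/\sqrt\tau+N(0,1)$. For $\tau<\tau'$, $X_\tau$ has the law of $X_{\tau'}+X'$, where $X'$ is independent and, by comparing variances, nondegenerate. The score of the sum is the conditional expectation of the score of $X_{\tau'}$ given the sum. So $\tau J(\tau)\le\tau'J(\tau')$, with equality only if the score of $X_{\tau'}$ is a function of $X_{\tau'}+X'$. Taking two distinct values of $X'$ would then make that score periodic, which is impossible for an integrable density.

\pf{Proposition \ref{p2}} The matrix with rows $\xi_i^T$ has the same column space, in law, as the first $s$ columns $O_1$ of a Haar matrix $O\in SO(n)$. We may thus write $G(v)=\diag(\lambda)G_u\diag(\lambda)$, where
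$$
G_u=O_1\{O_1^T\diag(u)O_1\}^{-1}O_1^T,\qquad u_i=\lambda_i^2/v_i .
$$
For $u$ in a cube $[1/K,K]^n$, the map $(O,u)\mapsto G_u$ is Lipschitz for the Frobenius and Euclidean norms, uniformly in $n$. A $1$-Lipschitz function on $SO(n)$ deviates from its mean by more than $x$ with probability at most $2e^{-cnx^2}$ (Meckes, 2019). The off-diagonal entries of $G_u$ have mean zero, as one sees by changing the signs of two rows of $O$. Hence their fourth moments are at most $Cn^{-2}$, and $E\|G_u^\circ\|_4\le C$.

The function $\|G_u^\circ\|_4$ is also Lipschitz, and the cube has a $1$-net of at most $(C\sqrt n)^n$ points. By the union bound and the Borel--Cantelli lemma, almost surely $\sup_u\|G_u^\circ\|_4\le C\sqrt{\log n}$ for all large $n$. Letting $K$ run through the integers gives Condition \ref{c2}(b) for all $f$ at once. The same concentration inequality shows that the diagonal of $O_1O_1^T$ tends uniformly to $\kappa$. Lemma \ref{l2}(a), applied to the design $O_1$ with $v_i=\lambda_i^{-2}$, then gives Condition \ref{c2}(a).

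\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Advani, M. and Ganguli, S. (2016). Statistical mechanics of optimal convex inference in high dimensions. \emph{Phys. Rev. X} 6, 031034.

Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborov\'a, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci.} 116, 5451--5460.

Bean, D., Bickel, P. J., El Karoui, N. and Yu, B. (2013). Optimal $M$-estimation in high-dimensional regression. \emph{Proc. Natl. Acad. Sci.} 110, 14563--14568.

Bickel, P. J. (1982). On adaptive estimation. \emph{Ann. Statist.} 10, 647--671.

Blachman, N. M. (1965). The convolution inequality for entropy powers. \emph{IEEE Trans. Inform. Theory} 11, 267--271.

Bradic, J., Fan, J. and Wang, W. (2011). Penalized composite quasi-likelihood for ultrahigh dimensional variable selection. \emph{J. R. Statist. Soc. B} 73, 325--349.

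Chatterjee, S. (2009). Fluctuations of eigenvalues and second order Poincar\'e inequalities. \emph{Probab. Theory Related Fields} 143, 1--40.

Compton, S. and Schramm, T. (2026). Algorithms for adaptive and heteroskedastic linear regression at the computational threshold. arXiv:2608.18402.

Donoho, D. and Montanari, A. (2016). High dimensional robust $M$-estimation: asymptotic variance via approximate message passing. \emph{Probab. Theory Related Fields} 166, 935--969.

Dudeja, R., Sen, S. and Lu, Y. M. (2022). Spectral universality of regularized linear regression with nearly deterministic sensing matrices. arXiv:2208.02753.

El Karoui, N., Bean, D., Bickel, P. J., Lim, C. and Yu, B. (2013). On robust regression with high-dimensional predictors. \emph{Proc. Natl. Acad. Sci.} 110, 14557--14562.

Feng, O. Y., Kao, Y.-C., Xu, M. and Samworth, R. J. (2026). Optimal convex $M$-estimation via score matching. \emph{Ann. Statist.}; arXiv:2403.16688.

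Gorini, N., Jones, C., Kunisky, D. and Pesenti, L. (2026). Universality of first-order methods on random and deterministic matrices. arXiv:2604.11729.

Huber, P. J. (1973). Robust regression: asymptotics, conjectures and Monte Carlo. \emph{Ann. Statist.} 1, 799--821.

Kiefer, J. (1957). Invariance, minimax sequential estimation, and continuous time processes. \emph{Ann. Math. Statist.} 28, 573--601.

Ledoux, M. (2001). \emph{The Concentration of Measure Phenomenon}. American Mathematical Society.

Lei, L., Bickel, P. J. and El Karoui, N. (2018). Asymptotics for high dimensional regression $M$-estimates: fixed design results. \emph{Probab. Theory Related Fields} 172, 983--1079.

Lepskii, O. V. (1991). On a problem of adaptive estimation in Gaussian white noise. \emph{Theory Probab. Appl.} 35, 454--466.

Li, Y., Fan, Z., Sen, S. and Wu, Y. (2024). Random linear estimation with rotationally-invariant designs: asymptotics at high temperature. \emph{IEEE Trans. Inform. Theory} 70.

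Ma, J. and Ping, L. (2017). Orthogonal AMP. \emph{IEEE Access} 5, 2020--2033.

Maleki, A., Sen, S., Balakrishnan, S. et al. (2026). High-dimensional statistics: reflections on progress and open problems. arXiv:2605.05076.

McKean, H. P. (1966). Speed of approach to equilibrium for Kac's caricature of a Maxwellian gas. \emph{Arch. Rational Mech. Anal.} 21, 343--367.

Meckes, E. S. (2019). \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press.

Minka, T. P. (2001). Expectation propagation for approximate Bayesian inference. \emph{Proc. 17th Conf. Uncertainty in Artificial Intelligence}, 362--369.

Montanari, A. and Tse, D. (2006). Analysis of belief propagation for non-linear problems: the example of CDMA. \emph{Proc. IEEE Information Theory Workshop}, 160--164.

Nourdin, I., Peccati, G. and Reinert, G. (2009). Second order Poincar\'e inequalities and CLTs on Wiener space. \emph{J. Funct. Anal.} 257, 593--609.

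Opper, M. and Winther, O. (2005). Expectation consistent approximate inference. \emph{J. Mach. Learn. Res.} 6, 2177--2204.

Rangan, S., Schniter, P. and Fletcher, A. K. (2019). Vector approximate message passing. \emph{IEEE Trans. Inform. Theory} 65, 6664--6684.

Stam, A. J. (1959). Some inequalities satisfied by the quantities of information of Fisher and Shannon. \emph{Information and Control} 2, 101--112.

Stein, C. (1956). Efficient nonparametric testing and estimation. \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.} 1, 187--195.

Steutel, F. W. and van Harn, K. (2004). \emph{Infinite Divisibility of Probability Distributions on the Real Line}. Marcel Dekker.

}

\end{document}
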